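# Near-Optimal Stochastic Matching with Few Queries in Hypergraphs and Weighted Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In stochastic matching, each edge of a known hypergraph exists independently with probability at least $p$. We must choose a low-degree set of edges to query that nearly preserves the expected maximum matching. We show that, for every fixed rank $k$, a $(1-\varepsilon)$-approximation needs only $\mathrm{poly}(1/\varepsilon)/p$ non-adaptive queries per vertex. Previous ratios were of order $1/k$. The result extends to kidney exchange with cycles of any fixed length, and answers a question of Blum et al.

For arbitrarily weighted graphs, we give a polynomial-time $(1-\varepsilon)$-approximation with $O(\varepsilon^{-3}/p+\varepsilon^{-6})$ queries per vertex. The best previous ratio with $\mathrm{poly}(1/p)$ queries was $0.68$. For arbitrarily weighted hypergraphs, $\exp(\tilde O(1/\varepsilon))/p$ queries suffice, and $\exp(\varepsilon^{-\Omega(1)})$ are necessary already in rank three.

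## 1. Introduction

Let $G=(V,E)$ be a finite hypergraph whose edges are nonempty sets of size at most $k$, with weights $w_e>0$. Each vertex $v$ is *alive* with probability $\sigma_v\ge\sigma>0$. Each edge $e$ has a *coin* that succeeds with probability $p_e\ge p>0$. All these bits are independent. We write $\omega$ for their outcome and $P$ for its law. An edge is *realized* if its coin succeeds and all its vertices are alive. The standard model has $\sigma=1$.

For $H\subseteq E$, let $f_H(\omega)$ be the maximum weight of a matching of realized edges of $H$, and let $\mathrm{opt}(H)=\mathbb E_Pf_H$. Call $H$ an **$\varepsilon$-sparsifier** if $\mathrm{opt}(H)\ge(1-\varepsilon)\,\mathrm{opt}(G)$. Its (maximum) degree is the number of non-adaptive queries per vertex.

### Previous results

* **Unweighted graphs.** Blum et al. [6] introduced the problem. Behnezhad, Derakhshan and Hajiaghayi [4] obtained $\varepsilon$-sparsifiers of degree $O_{\varepsilon,p}(1)$. Behnezhad [2] recently obtained degree $O(\varepsilon^{-2}/p+\varepsilon^{-3})$ and a lower bound of $\Omega(1/(\varepsilon p))$.
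* **Weighted graphs.** Behnezhad and Derakhshan [3] obtained ratio $1-\varepsilon$, with a degree bound at least exponential in $1/p$. Derakhshan and Saneian [7] obtained ratio $0.68$ with degree $O(1/p)$, and asked how far the ratio can be pushed with degree $\mathrm{poly}(1/p)$.
* **Hypergraphs.** With constantly many queries per vertex, Blum et al. [6] obtained ratio $2/k-\varepsilon$ adaptively and $(1-\varepsilon)\frac{(2/k)^2}{2/k+1}$ non-adaptively. Motivated by three-way kidney exchanges, they asked whether these ratios can be improved, allowing exponential time. The later frameworks of Maehara and Yamaguchi [9] and of Dughmi, Kalayci and Patel [8] also give ratios of order $1/k$. To my knowledge, ratio $1-\varepsilon$ was not known for any $k\ge3$, even adaptively.

### New results

**Theorem 1 (hypergraphs).** For every $k\ge2$ there is $C=C(k)$ such that, for every $\varepsilon\in(0,1/2)$, every instance has an $\varepsilon$-sparsifier of degree at most

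* (a) $\big(W/(\varepsilon\sigma)\big)^{C}/p$, if all weights lie in $[1,W]$;
* (b) $\varepsilon^{-C/\varepsilon}\sigma^{-C}/p$, for arbitrary weights.

The sparsifier can be found by exhaustive search, without making queries. For $k\ge3$ and small $\varepsilon$, outputting a $(1-\varepsilon)$-approximate matching is NP-hard even when $p=\sigma=1$. Theorem 1 is therefore a statement about query complexity.

**Corollary 2 (kidney exchange).** Suppose each arc of a digraph survives independently with probability at least $p$. Fix a list of allowed cycles and paths, each on at most $k$ vertices. We seek vertex-disjoint surviving members of the list with the most arcs in total. Then $(\varepsilon p)^{-O_k(1)}$ non-adaptive arc queries per vertex give a $1-\varepsilon$ fraction of the expected optimum.

*Proof.* Form a hypergraph whose vertices are the vertices and arcs of the digraph. An arc is alive if it survives, and all other bits equal $1$. Each allowed cycle or path becomes the edge consisting of its vertices and arcs, weighted by its number of arcs. Apply Theorem 1(a) with rank $2k$, $W=k$ and $\sigma=p$, and query the arcs appearing in $H$. Each edge of $H$ contributes at most two queried arcs at each of its vertices. ∎

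**Theorem 3 (weighted graphs).** Let $G$ be a simple graph with arbitrary weights, and let $\sigma=1$. A randomized algorithm, running in time polynomial in the input size, $1/\varepsilon$ and $1/p$, outputs $H$ of degree $O(\varepsilon^{-3}/p+\varepsilon^{-6})$ with $\mathbb E\,\mathrm{opt}(H)\ge(1-\varepsilon)\,\mathrm{opt}(G)$.

**Theorem 4 (lower bounds).** Let $\sigma=1$.

* (a) For $p\le1/2$ and $\varepsilon\le1/(8k)$, some unweighted rank-$k$ instance has no $\varepsilon$-sparsifier of degree below $(4k\varepsilon)^{-(k-1)}/(2p)$.
* (b) There is $c>0$ such that, for all small $\varepsilon$, some weighted rank-3 instance with $p=1/2$ has no $\varepsilon$-sparsifier of degree below $2^{\varepsilon^{-c}}$.

So the dependence on $p$ in Theorems 1 and 3 is optimal, and the exponent in Theorem 1(a) must grow with $k$. With arbitrary weights, polynomial dependence on $1/\varepsilon$ is possible in rank two and impossible in rank three. I do not determine the optimal exponents of $1/\varepsilon$.

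### Method and credits

The starting point is the idea that Arar, Chechik, Cohen, Stein and Wajc [1] used for dynamic matching. They sample edges independently in proportion to a fractional matching, and then use an edge-colouring theorem to find a large integral matching in the low-degree sample.

Here one sample must serve most outcomes $\omega$. As in [4, 5], we keep the edges that the optimum uses often and rebuild the rest fractionally. This requires the availability of different vertices to be weakly correlated. For graphs, that has been proved using alternating paths, which hypergraphs lack.

The main new step, in Section 3.1, is to take the marginals of the optimum under a *different law* on outcomes. This law maximizes the expected optimum, plus a convex bonus, minus a relative-entropy penalty. Maximality forces weak correlations, and the penalty pays for returning to $P$. The step is related in spirit to correlation rounding and to the low-entropy decompositions of Eldan [14]. Other borrowed ideas are credited where they are used.

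## 2. Tools

Constants in $O(\cdot)$ depend only on $k$. We write $\mathrm{KL}$ for relative entropy and $\mathrm{Ent}$ for Shannon entropy, with natural logarithms. We use four known facts.

**(T1) Gibbs variational principle.** If $\nu\propto Pe^{g}$, then every law $\rho$ on the support of $P$ satisfies
$$\mathbb E_\rho g-\mathrm{KL}(\rho\|P)=\log\mathbb E_Pe^g-\mathrm{KL}(\rho\|\nu).$$
In particular, $\mathbb E_\rho g\le \mathrm{KL}(\rho\|P)+\log\mathbb E_Pe^g$.

**(T2) Bounded differences** [10, Section 6.1]. Suppose changing the $i$-th of several independent variables changes $g$ by at most $c_i$. Then $\log\mathbb Ee^{t(g-\mathbb Eg)}\le t^2\sum_ic_i^2/8$.

**(T3) Self-bounding functions** (Maurer; see [10, Theorem 6.19]). Let $g\ge0$ be a function of independent variables. Suppose $g_i\le g$ does not depend on variable $i$, and $\sum_i(g-g_i)^2\le ag$. Then $\log\mathbb Ee^{tg}\le(t+at^2)\,\mathbb Eg$ for $0\le t\le1/a$.

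**(T4) Edge colouring** (Molloy and Reed [11]). Consider a $k$-uniform hypergraph of degree at most $\Delta\ge2$ in which any two edges share at most one vertex. Its edges can be partitioned into $\Delta+O(\Delta^{1-1/k}\log^4\Delta)$ matchings.

**Lemma 5 (change of measure).** Suppose all weights are at most $W$, and $0<t\le1/((k+1)W)$. For every $H$ and every law $\rho$,
$$\mathbb E_\rho f_H\le \mathrm{KL}(\rho\|P)/t+\big(1+(k+1)Wt\big)\,\mathrm{opt}(H).$$

*Proof.* Fix an optimal matching. Setting one bit to $0$ lowers $f_H$ by at most the weight of the matching edge that uses the bit, if there is one. Each edge uses at most $k+1$ bits. So (T3) applies with $a=(k+1)W$. Now apply (T1) to $tf_H$. ∎

**Lemma 6 (sample and colour).** Let $y\ge0$ be a vector on the edges of a rank-$k$ hypergraph, with parallel edges allowed. Suppose the total value of $y$ is at most $1$ at each vertex and at most $\xi$ at each pair of vertices. Keep each edge independently with probability at least $\Delta y_e$, where $\Delta\ge2$. The kept edges contain a matching of expected weight at least
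$$\big(1-O(\Delta\xi+\Delta^{-1/(2k)})\big)\textstyle\sum_e w_ey_e .$$

*Proof.* We may assume the probabilities equal $\Delta y_e$. Condition on keeping $e$. Another kept edge shares two vertices with $e$ with probability at most $k^2\Delta\xi$. By Chebyshev's inequality, some vertex of $e$ lies in more than $\Delta+\Delta^{2/3}$ other kept edges with probability at most $k\Delta^{-1/3}$. Discard $e$ in either case.

Pad the remaining edges to size $k$ with private vertices. By (T4), they split into $(1+O(\Delta^{-1/(2k)}))\Delta$ matchings. Take the heaviest one. ∎

## 3. Proof of Theorem 1(a)

Let $\eta=c_0\varepsilon\sigma/W$, where $c_0=c_0(k)>0$ is small. Let $b=b(k)$ be a large integer, fixed in Section 3.3. Put $J=2k$ and
$$\theta_1=\eta,\quad\theta_{j+1}=\theta_j^{\,b},\quad \beta_j=2\theta_{j+1},\quad K_j=\theta_j^{-k(k+1)},\quad\Delta=\eta^{-2k},\quad d=2\Delta K_J .$$

For each $\omega$, fix a maximum-weight realized matching $M=M(\omega)$. For a law $\nu$ on the support of $P$, define
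$$q_e=\nu(e\in M),\qquad q(S)=\sum_{e\supseteq S}q_e,\qquad N=\sum_eq_e,\qquad \mathrm{val}=\sum_ew_eq_e .$$
Then $q(v)\le1$ for each vertex, $\sum_vq(v)\le kN$, and $N\le\mathrm{val}\le WN$.

### 3.1 Choosing the law

A *scheme* consists of a set $F\subseteq E$ and families $\mathcal D_1,\dots,\mathcal D_{J+1}$ of vertex sets of size one or two. A set is *$j$-heavy* if it belongs to $\mathcal D_1\cup\dots\cup\mathcal D_j$.

For an edge $e$, take the graph whose vertices are the $j$-heavy vertices of $e$ and whose edges are the $j$-heavy pairs among them. Let $\pi_j(e)$ be the family of vertex sets of its components. The integer $2|\bigcup\pi_j(e)|-|\pi_j(e)|$ lies in $[0,2k-1]$, and it strictly increases whenever $\pi_{j+1}(e)\ne\pi_j(e)$. Hence there is a least $j\le J$ with $\pi_j(e)=\pi_{j+1}(e)$.

For $e\notin F$, we call this $j$ the *level* of $e$. The members of $\pi(e):=\pi_j(e)$ are the *clusters* of $e$, and its remaining vertices are *light*. Clusters are tagged with their level, so clusters of different levels count as different. Edges of $F$ have no clusters. For a cluster $C$, let
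$$X_C=\mathbf 1[\,C\text{ is a cluster of an edge of }M\,],\qquad a_C=\mathbb E_\nu X_C=\sum_{e:\,C\in\pi(e)}q_e\le 1 .$$

**Choose the law $\nu$ and the scheme jointly to maximize**
$$\Psi=\mathrm{val}-\frac{\mathrm{KL}(\nu\|P)}{\eta}+\eta\Big[\sum_{e\in F}\Big(q_e-\frac{p_e}d\Big)+\sum_{j}\sum_{S\in\mathcal D_j}\big(q(S)-\theta_j\big)\Big]+\eta^2\|a\|_2^2 .$$
A maximizer exists by compactness. For the rest of Section 3, all notation refers to this maximizer, and $\omega\sim\nu$ unless stated otherwise.

**Lemma 7.**

1. If $S$ is $j$-heavy, then $q(S)\ge\theta_j/2$. Any other set of size one or two has $q(S)\le2\theta_j$. Similarly, $q_e\ge p_e/(2d)$ for $e\in F$, and $q_e\le2p_e/d$ for $e\notin F$.
2. We have $\mathrm{val}-\mathrm{KL}(\nu\|P)/\eta\ge\mathrm{opt}(G)-O(\eta)N$. Moreover, $\mathrm{KL}(\nu\|P)\le N\le3\,\mathrm{opt}(G)$.
3. Every function $Z$ of $\omega$ satisfies $\mathbb E\,\big\|\mathbb E[X\mid Z]-a\big\|_2^2\le\eta^{-3}\,\mathrm{Ent}(Z)$.

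*Proof.* (1) Adding $S$ to $\mathcal D_j$, or removing it, changes $\pi(e)$ only for $e\supseteq S$. So it changes $a$ by at most $2kq(S)$ in $\ell_1$. It therefore changes $\eta^2\|a\|_2^2$ by at most $4k\eta^2q(S)\le\eta q(S)/2$.

Maximality now gives $q(S)-\theta_j\le q(S)/2$ if $S\notin\mathcal D_j$, and $\theta_j-q(S)\le q(S)/2$ if $S\in\mathcal D_j$. Since the $\theta_j$ decrease, the claim follows. The argument for $F$ is identical.

(2) The law $P$ with the empty scheme has $\Psi=\mathrm{opt}(G)$. At the maximizer, the last two terms of $\Psi$ total at most $O(\eta)N$. This proves the first inequality. It follows that
$$\mathrm{KL}(\nu\|P)\le\eta(1+O(\eta))\,\mathrm{val}\le N.$$
Lemma 5 with $t=2\eta$ and $H=E$ then gives
$$\mathrm{val}\le(\tfrac12+O(\eta))\,\mathrm{val}+(1+O(\eta W))\,\mathrm{opt}(G).$$
Hence $N\le\mathrm{val}\le3\,\mathrm{opt}(G)$.

(3) Keep the scheme fixed and regard $\Psi$ as a function of the law $\rho$. Put
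$$\Psi_0(\rho)=\Psi(\rho)-\eta^2\|\mathbb E_\rho X-a\|_2^2,$$
where $a=\mathbb E_\nu X$ is fixed. The quadratic terms cancel, so $\eta\Psi_0(\rho)=\mathbb E_\rho g-\mathrm{KL}(\rho\|P)$ for some function $g$.

We have $\Psi_0(\rho)\le\Psi(\rho)\le\Psi(\nu)=\Psi_0(\nu)$, so $\nu$ maximizes $\Psi_0$. By (T1), $\nu\propto Pe^g$ and $\Psi_0(\nu)-\Psi_0(\rho)=\mathrm{KL}(\rho\|\nu)/\eta$. The inequality $\Psi(\rho)\le\Psi(\nu)$ thus reads
$$\|\mathbb E_\rho X-a\|_2^2\le\eta^{-3}\,\mathrm{KL}(\rho\|\nu).$$
Take $\rho=\nu(\cdot\mid Z=z)$, for which $\mathrm{KL}(\rho\|\nu)=-\log\nu(Z=z)$, and average over $z$. ∎

Part 1 has two consequences. The first uses $\pi_j(e)=\pi_{j+1}(e)$.

> **Separation.** Let $e$ have level $j$. Every light vertex $v$ of $e$ has $q(v)\le\beta_j$. Any two vertices $u,v\in e$ that are not in a common cluster of $e$ have $q(\{u,v\})\le\beta_j$.

For the second, there are at most $2kN/\theta_j$ $j$-heavy vertices, and each vertex lies in at most $2k/\theta_j$ $j$-heavy pairs. Clusters are connected and have size at most $k$. So the number of level-$j$ clusters is
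$$m_j=O(N\theta_j^{-k}).\tag{1}$$

### 3.2 A fractional matching

Let $E_j$ be the set of level-$j$ edges all of whose clusters satisfy $a_C\ge\theta_j^{k+1}$. By (1), the edges outside $F\cup E_1\cup\dots\cup E_J$ have total $q$-value $O(\eta)N$. For $e\in E_j$, define
$$Y_e=\prod_{v\text{ light in }e}\frac{\mathbf 1[v\text{ alive}]}{\sigma_v},\qquad c_e=\prod_{C\in\pi(e)}\frac1{a_C},\qquad x_e=q_e\,c_e\,Y_e\prod_{C\in\pi(e)}X_C .$$
The product $c_eY_e$ has at most $k$ factors, each at most $\theta_j^{-(k+1)}$. Hence $c_e\le K_j$, $Y_e\le K_j$ and $x_e\le K_jq_e$.

We next show that $x$ has nearly the weight of $q$ and rarely overloads a cluster.

### 3.3 Decorrelation

Fix a level $j$ and drop the subscript from $\theta_j,\beta_j,K_j,m_j$. In this subsection, sums over edges range over $E_j$. A *labelling* assigns one of four labels to each level-$j$ cluster. Let $z=z(\omega)$ be a labelling that depends on $\omega$ in an arbitrary way. The exponents $O(1)$ below do not depend on $b$.

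**Lemma 8.** Let $h_e$ be fixed functions from labellings to $[-1,1]$. Then
$$\Big|\mathbb E\sum_eq_eh_e(z)(Y_e-1)\Big|\le\theta^{-O(1)}\beta^{1/2}N .$$

*Proof.* For a fixed labelling $\zeta$, let $G_\zeta=\sum_eq_eh_e(\zeta)(Y_e-1)$. It has mean zero under $P$. By separation, it depends only on vertices with $q(v)\le\beta$, and the bit of $v$ changes it by at most $Kq(v)$. The squares of these bounds sum to at most $s=K^2\beta kN$.

Use $e^{tG_z}\le\sum_\zeta e^{tG_\zeta}$ together with (T1) and (T2). For every $t>0$,
$$\mathbb E_\nu G_z\le\frac{\mathrm{KL}(\nu\|P)+m\log4}{t}+\frac{ts}8 .$$
Take $t=\beta^{-1/2}$ and apply Lemma 7(2) and (1). The same argument applies to $-G_z$. ∎

**Lemma 9.** For $B\in\pi(e)$, let $g_{e,B}$ be a fixed function from labellings to $[-1,1]$ that depends only on the labels of $\pi(e)\setminus\{B\}$. Then
$$\Big|\mathbb E\sum_e\sum_{B\in\pi(e)}q_e\,g_{e,B}(z)(X_B-a_B)\Big|\le\theta^{-O(1)}\beta^{1/(4k)}N .$$

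*Proof.* The double sum equals $\langle u,X-a\rangle$, taken over level-$j$ clusters, where
$$u_B=\sum_{e:\,B\in\pi(e)}q_e\,g_{e,B}(z)\in[-1,1].$$
We approximate $u$ by a vector of low entropy.

Let $\delta=\beta^{1/(2k)}$. Let $\mathcal R$ contain each level-$j$ cluster independently with probability $\delta$, independently of $\omega$. Define
$$\hat u_B=\sum_{e:\,B\in\pi(e)}q_e\,g_{e,B}(z)\,\delta^{-(|\pi(e)|-1)}\,\mathbf 1[\pi(e)\setminus\{B\}\subseteq\mathcal R].$$

Given $\omega$, this has mean $u_B$. The terms of $e$ and $e'$ are uncorrelated unless the two edges share a cluster other than $B$. In that case their covariance is at most $\delta^{-k}q_eq_{e'}$ in absolute value. For fixed $e$, separation shows that such edges $e'$ have total $q$-value at most $k\beta$. So the conditional variance of $\hat u_B$ is at most $\delta^{-k}k\beta=k\beta^{1/2}$.

Let $\tilde u_B$ be $\hat u_B$ clipped to $[-1,1]$. Clipping only moves it closer to $u_B$, so
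$$\mathbb E\,|\langle u-\tilde u,X-a\rangle|\le m\sqrt k\,\beta^{1/4}.$$

Now fix $\mathcal R$. The vector $\tilde u$ is a function of the restriction $Z=z|_{\mathcal R}$, and $\mathrm{Ent}(Z)\le|\mathcal R|\log4$. By Cauchy–Schwarz and Lemma 7(3),
$$|\mathbb E\langle\tilde u,X-a\rangle|=\big|\mathbb E\langle\tilde u,\mathbb E[X\mid Z]-a\rangle\big|\le\sqrt{m\,\eta^{-3}|\mathcal R|\log4}.$$
The average of the right side over $\mathcal R$ is at most $m\sqrt{\eta^{-3}\delta\log4}$. Conclude using (1) and $\eta\ge\theta$. ∎

Since $\beta=2\theta^b$ and $\theta\le\eta$, we can now fix $b=b(k)$ so large that both of the following hold. First, the bounds of Lemmas 8 and 9, multiplied by $K$, are $O(\eta)N$. Second,
$$\xi:=\sum_{j\le J}K_j\beta_j\le\eta/\Delta.\tag{2}$$

Let $\ell_C=\sum_{e:\,C\in\pi(e)}x_e$ be the load of a cluster $C$.

**Lemma 10.** At each level,
$$\mathbb E\sum_ew_ex_e\ge\sum_ew_eq_e-O(\eta W)N\qquad\text{and}\qquad\mathbb E\sum_C(\ell_C-1)_+=O(\eta)N .$$

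*Proof.* Order the clusters arbitrarily. For $I\subseteq\pi(e)$, telescoping gives
$$Y_e\prod_{B\in I}X_B-\prod_{B\in I}a_B=(Y_e-1)\prod_{B\in I}X_B+\sum_{B\in I}(X_B-a_B)\prod_{\substack{B'\in I\\B'<B}}X_{B'}\prod_{\substack{B'\in I\\B'>B}}a_{B'}.\tag{3}$$

For the first claim, $w_e(x_e-q_e)$ equals $q_ew_ec_e$ times (3) with $I=\pi(e)$. We have $w_ec_e\le WK$. Apply Lemmas 8 and 9 with labels $z_C=X_C$.

For the second claim, let $t_C=\mathbf 1[\ell_C>1]$. If $t_C=1$, then $X_C=1$. Also,
$$\sum_{e:\,C\in\pi(e)}q_ec_e\prod_{B\in\pi(e)\setminus\{C\}}a_B=\sum_{e:\,C\in\pi(e)}\frac{q_e}{a_C}\le1.$$
Therefore
$$\sum_C(\ell_C-1)_+\le\sum_eq_ec_e\sum_{C\in\pi(e)}t_C\Big(Y_e\prod_{B\in\pi(e)\setminus\{C\}}X_B-\prod_{B\in\pi(e)\setminus\{C\}}a_B\Big).$$
Expand by (3) with $I=\pi(e)\setminus\{C\}$, and use the labels $z_C=(X_C,t_C)$. For each $e$, the coefficients of $Y_e-1$ and of $X_B-a_B$ are functions of the labels, bounded by $kKq_e$. The coefficient of $X_B-a_B$ involves only labels of $\pi(e)\setminus\{B\}$. So Lemmas 8 and 9 apply. ∎

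### 3.4 Sampling and rounding

Modify $x$, at all levels, in two steps.

1. Set $x_e=0$ if $M$ covers a light vertex of $e$. At level $j$ this has probability at most $k\beta_j$, and $x_e\le K_jq_e$. The expected decrease in $\sum_e x_e$ is at most $k\xi N$.
2. Divide each $x_e$ by $\max\{1,\max_{C\in\pi(e)}\ell_C\}$, using the original loads. This decreases $\sum_ex_e$ by at most $\sum_C(\ell_C-1)_+$.

Call the result $y$. By Lemma 10,
$$\mathbb E\sum_ew_ey_e\ge\sum_{e\notin F}w_eq_e-O(\eta W)N.\tag{4}$$

Fix $\omega$. Call the following sets *nodes*: the clusters with $X_C=1$, and the single vertices not covered by $M$. Nodes are pairwise disjoint, and are disjoint from the edges of $M\cap F$.

Every edge with $y_e>0$ is a union of at most $k$ nodes, namely its clusters and its light vertices. All its vertices are alive, because its clusters are covered by $M$ and $Y_e>0$.

Regard these edges as a hypergraph on the nodes. Each cluster has $y$-load at most $1$. By separation and $y_e\le K_jq_e$, each uncovered vertex and each pair of nodes has load at most $\sum_jK_j\beta_j=\xi\le1$. So $y$ meets the load conditions of Lemma 6.

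**The sample.** Let $H_0$ contain $F$, together with each $e\notin F$ independently with probability $dq_e/(2p_e)$. This probability is at most $1$ by Lemma 7(1). The sample is independent of $\omega$.

Obtain $\omega'$ from $\omega\sim\nu$ by redrawing the coins of $E\setminus F$ independently with their original probabilities. Let $\nu'$ be its law. Redrawing preserves $P$, so the data-processing inequality gives $\mathrm{KL}(\nu'\|P)\le\mathrm{KL}(\nu\|P)$.

Given $\omega$, each $e\notin F$ is sampled and has a successful new coin with probability $dq_e/2\ge\Delta y_e$, independently. The edges of $M\cap F$ remain realized in $\omega'$. Add to them the matching from Lemma 6. By (2), (4) and $\Delta^{-1/(2k)}=\eta$,
$$\mathbb E f_{H_0}(\omega')\ge\mathrm{val}-O(\eta W)N .$$

**The degree.** By Lemma 7(1), the expected degree of $v$ in $H_0$ is at most $2dq(v)/p$. Delete all edges at vertices of degree above $D=2d/(\eta p)$. By Markov's inequality, the expected number of such vertices is at most $\eta kN$. Each costs any matching at most $W$. Hence some fixed $H$ of degree at most $D$ satisfies
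$$\mathbb E_{\nu'}f_H\ge\mathrm{val}-O(\eta W)N.$$

**Returning to $P$.** Apply Lemma 5 with $t=\eta$, and then Lemma 7(2):
$$(1+O(\eta W))\,\mathrm{opt}(H)\ \ge\ \mathrm{val}-\frac{\mathrm{KL}(\nu\|P)}\eta-O(\eta W)N\ \ge\ (1-O(\eta W))\,\mathrm{opt}(G).$$
Since $\eta W\le c_0\varepsilon$, the set $H$ is an $\varepsilon$-sparsifier when $c_0$ is small. Finally, $D=\eta^{-O(1)}/p$. This proves Theorem 1(a). ∎

## 4. Graphs with bounded weights

For graphs we can sample from the marginals under $P$ itself, which gives an efficient algorithm.

The analysis uses monomer–dimer distributions with prescribed marginals and their alternating-path coupling. Both are classical tools; see [15], and [17] for a recent use. Step 2 follows the martingale argument of Behnezhad [2]. His matching distribution preserves vertex marginals, whereas weights require control of edge marginals. Step 3 uses the resampling idea from the proof of the spread lemma in [16].

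**Proposition 11.** Let $G$ be a simple graph with $\sigma=1$ and weights in $[1,W]$. Let $\varepsilon\in(0,1/2]$ and $R=\lceil\varepsilon^{-3}(1/p+W)\rceil$. Using $R|E|$ maximum-weight matching computations, one can sample $H$ of degree at most $2R$ with $\mathbb E\,\mathrm{opt}(H)\ge(1-13\varepsilon)\,\mathrm{opt}(G)$.

*Proof.* Let $M^*(\omega)$ be the output of a fixed maximum-weight matching algorithm. Put $q_e=P(e\in M^*)$ and $N=\sum_eq_e\le\mathrm{opt}(G)$. Ignore edges with $q_e=0$.

For each edge $e$ separately, simulate $R$ outcomes. Put $e$ in $H_0$ if it lies in $M^*$ for at least one of them. Edges thus enter $H_0$ independently, with probabilities $r_e=1-(1-q_e)^R$. These satisfy
$$r_e\le Rq_e,\qquad 1-r_e\le\frac{1-r_e}{r_e}\le\frac1{Rq_e}.\tag{5}$$

Obtain $H$ by deleting all edges at vertices of degree above $2R$. By Chebyshev's inequality, $v$ is such a vertex with probability at most $q(v)/R$. The expected loss is at most $2WN/R\le2\varepsilon\,\mathrm{opt}(G)$. It remains to analyse $H_0$.

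**Step 1: prescribing marginals.** For $\lambda\in\mathbb R_{>0}^E$ and an edge set $A$, let $\mu_A$ be the law on matchings $M\subseteq A$ proportional to $\prod_{e\in M}\lambda_e$. Let $Z_A(\lambda)$ be its normalizing constant. Take $A$ to be the realized edge set, put $x=(1-\varepsilon)q$, and consider
$$\Phi(t)=\mathbb E\log Z_A(e^t)-\langle t,x\rangle,\qquad t\in\mathbb R^E.$$
Since $\log Z_A(e^t)\ge\sum_{e\in M^*}\max\{t_e,0\}$, we have $\Phi(t)\ge\varepsilon\sum_eq_e|t_e|$. So $\Phi$ has a minimizer $t$. With $\lambda=e^t$, the vanishing of its gradient says that $\mathbb E\,\mu_A(e\in M)=x_e$ for all $e$.

Draw $A$, and then $M\sim\mu_A$. Let $I_v$ indicate that $M$ does not cover $v$. Then $\mathbb EI_v\ge\varepsilon$.

**Step 2: total covariance.** Let $\psi(A)\in[0,1]^V$ be the mean of $(I_v)_v$ under $\mu_A$. We claim that, for any edge set $A$ and any set $T\subseteq A$ of edges with a common vertex,
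$$\|\psi(A)-\psi(A\setminus T)\|_1\le2\,\mu_A(M\cap T\ne\emptyset).\tag{6}$$

To see this, draw $M_1\sim\mu_A$ and $M_2\sim\mu_{A\setminus T}$ independently. Let $Q$ be the component of $M_1\triangle M_2$ containing the edge of $M_1\cap T$, or let $Q=\emptyset$ if there is no such edge. The map $(M_1,M_2)\mapsto(M_2\triangle Q,\,M_1\triangle Q)$ is a probability-preserving involution. So $M_1\triangle Q\sim\mu_{A\setminus T}$. The sets covered by $M_1$ and $M_1\triangle Q$ differ only at the ends of $Q$, which proves (6).

Conditioning $\mu_A$ on $I_u=1$ amounts to deleting the edges at $u$. By (6),
$$\sum_v|\mathrm{Cov}(I_u,I_v\mid A)|\le2\,\mu_A(u\text{ is covered}).$$
Summed over $u$ and averaged over $A$, this is at most $4N$.

Next expose the coins $b_e$ one at a time. The martingale difference of $\psi(A)$ at $e$ is
$$\Gamma_e=(b_e-p_e)\,\mathbb E[\psi(A\cup e)-\psi(A\setminus e)\mid\text{earlier coins}].$$
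By (6), $\mathbb E\|\Gamma_e\|_1^2\le4p_e\,\mathbb E\,\mu_{A\cup e}(e\in M)=4x_e$. Orthogonality of martingale differences gives
$$\sum_{u,v}|\mathrm{Cov}(\psi_u,\psi_v)|\le\sum_e\mathbb E\|\Gamma_e\|_1^2\le4N.$$
By the law of total covariance, $\sum_{u,v}|\mathrm{Cov}(I_u,I_v)|\le8N$.

Call $e=uv$ *bad* if $\varphi_e:=\mathbb E[I_uI_v]<\varepsilon^2/2$. A bad edge has $|\mathrm{Cov}(I_u,I_v)|\ge\varepsilon^2/2$ and accounts for two ordered pairs. So there are at most $8N/\varepsilon^2$ bad edges.

We also need a bound on $\lambda_e$. Let $g=\mu_{A\setminus e}(I_u=I_v=1)$, which is independent of the coin of $e$. Under $\mu_{A\cup e}$, the edge $e$ is used with probability $\lambda_eg/(1+\lambda_eg)$. Both its ends are uncovered with probability $g/(1+\lambda_eg)\le g$. Hence $\varphi_e\le\mathbb Eg$, and
$$x_e\ge p\,\frac{\lambda_e}{1+\lambda_e}\,\varphi_e.\tag{7}$$

**Step 3: resampling.** Take $H_0$ independent of $(A,M)$, and let $U=M\cup(H_0\cap A)$. Given $(A,U)$, the law of $M$ on the matchings of $U$ is proportional to
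$$\prod_{e\in M}\lambda_e\prod_{e\in U\setminus M}r_e\ \propto\ \prod_{e\in M}\frac{\lambda_e}{r_e}.$$
Draw a fresh $M'$ from this conditional law. Then $\Pr(e\in M')=x_e$. Comparing each matching containing $e$ with the same matching without $e$ gives $\Pr(e\in M'\mid A,U)\le\lambda_e/(\lambda_e+r_e)$.

The set $M'\cap H_0$ is a realized matching in $H_0$. Any edge of $M'\setminus H_0$ lies in $M\setminus H_0$. Given $(A,U)$, the matching $M'$ is independent of $(M,H_0)$. Therefore
$$\Pr(e\in M'\setminus H_0)\le x_e(1-r_e)\frac{\lambda_e}{\lambda_e+r_e}.$$

For a bad edge, this is at most $1/R$ by (5). For any other edge, use $\lambda_e+r_e\ge r_e(1+\lambda_e)$, (5) and (7) to bound it by
$$\frac1R\cdot\frac{\lambda_e}{1+\lambda_e}\le\frac{2x_e}{Rp\varepsilon^2}\le2\varepsilon q_e .$$
Consequently,
$$\mathbb E\,\mathrm{opt}(H_0)\ge(1-3\varepsilon)\,\mathrm{opt}(G)-\frac{8WN}{R\varepsilon^2}\ge(1-11\varepsilon)\,\mathrm{opt}(G).$$
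Subtracting the loss from deleting high-degree vertices completes the proof. ∎

## 5. Arbitrary weights

In this section $\rho\ge2$ is a number, and $B_i$ is the set of edges with weight in $[\rho^i,\rho^{i+1})$. The first lemma is the greedy merging argument of Gupta and Peng [12].

**Lemma 12.** Let $T_i$ be matchings whose weights lie in a sequence of intervals, with a gap of a factor at least $\rho$ between consecutive intervals. Then $\bigcup_iT_i$ contains a matching of weight at least $\sum_iw(T_i)/(1+2k/\rho)$.

*Proof.* Select edges greedily by decreasing weight. A selected edge $e$ blocks at most $k$ edges in each lower interval. Their total weight is at most $kw_e\sum_{s\ge1}\rho^{-s}\le2kw_e/\rho$. ∎

A union of sparsifiers at many scales may have large degree. The next lemma repairs this while keeping the dependence on $1/p$ linear.

**Lemma 13.** Let each $H_i$ have degree at most an integer $D\ge1/p$. Suppose every interval $[x,\rho x]$ contains edge weights from at most four of the $H_i$. For an integer $t\ge1$, let $H$ consist of the edges of $\bigcup_iH_i$ that are among the $(4t+1)D$ heaviest at each of their vertices. Then
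$$\mathrm{opt}(H)\ge\mathrm{opt}\Big(\bigcup_iH_i\Big)-4k^2\sigma^{-k}\rho^{-t}\sum_i\mathrm{opt}(H_i).$$

*Proof.* Let $x_v$ be the largest weight rejected at $v$, or $0$ if there is none. Every matching loses at most $\sum_vx_v$.

If $x_v>0$, then at most $4tD$ edges at $v$ have weight in $[x_v,\rho^tx_v]$. So at least $D$ edges at $v$ weigh more than $\rho^tx_v$. Summing over $v$ gives
$$\sum_vx_v\le k\rho^{-t}\sum_iw(H_i)/D.$$

It remains to show $w(H_i)\le4kD\sigma^{-k}\,\mathrm{opt}(H_i)$. Mark each $e\in H_i$ independently with probability $1/(2kDp_e)\le1$. Select it if it is marked and its coin succeeds, which has probability $1/(2kD)$. A selected edge meets no other selected edge with probability at least $1/2$. Independently, its vertices are alive with probability at least $\sigma^k$. The edges passing these tests form a realized matching, which gives the bound. ∎

**Proof of Theorem 1(b).** Put $\rho=2k/\varepsilon$ and $L=\lceil1/\varepsilon\rceil$. For some residue $r$, the classes $B_i$ with $i\equiv r\pmod L$ carry at most an $\varepsilon$ fraction of the expected optimal weight. Delete them.

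The remaining edges form blocks $G_i$, each with weight ratio at most $\rho^L$, separated by factors of $\rho$. They satisfy $\sum_i\mathrm{opt}(G_i)\ge(1-\varepsilon)\,\mathrm{opt}(G)$. Theorem 1(a) gives $\varepsilon$-sparsifiers $H_i\subseteq G_i$ of degree at most $D=\lceil(\rho^L/(\varepsilon\sigma))^{O(1)}/p\rceil$.

Apply Lemma 12, and then Lemma 13 with $t=\lceil\log_2(4k^2\sigma^{-k}/\varepsilon)\rceil$. The resulting $H$ has degree at most $(4t+1)D$, and
$$\mathrm{opt}(H)\ge(1-2\varepsilon)\sum_i\mathrm{opt}(H_i)\ge(1-4\varepsilon)\,\mathrm{opt}(G).$$
Rescale $\varepsilon$. ∎

For graphs, overlapping windows of polynomial weight ratio suffice. The next lemma is a form of the matching composition lemma of Bernstein, Chen, Dudeja, Langley, Sidford and Tu [13]. We include a proof of the form we need.

**Lemma 14.** Let $G$ be a graph, $\rho=1/\varepsilon\ge2$, and $U_i=B_{i-1}\cup B_i\cup B_{i+1}$. For every outcome and all $H_i\subseteq U_i$,
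$$\sum_if_{U_i}\le12f_E\qquad\text{and}\qquad f_{\bigcup_iH_i}\ge(1-78\varepsilon)f_E-\sum_i(f_{U_i}-f_{H_i}).$$

*Proof.* For the first inequality, apply Lemma 12 to each residue class of $i$ modulo $4$.

For the second, let $S_0$ and $T_i$ be optimal realized matchings in $E$ and $H_i$. Start with $S=S_0$. For each $i$ in turn, we remove from $S$ all *marked* edges, meaning those of $(S\cap B_i)\setminus T_i$, and add only edges of $T_i$. At the end, $S\subseteq\bigcup_iT_i$. Throughout, $S$ lies in $S_0\cup\bigcup_iT_i$, which has weight at most $13f_E$.

In step $i$, consider the alternating paths and cycles of $(S\cap U_i)\triangle T_i$. An edge of $S\setminus U_i$ is either *high*, with weight at least $\rho^{i+2}$, or *low*, with weight below $\rho^{i-1}$. It can touch a component only at an end of a path.

1. For each path end covered by a high edge, delete from $S$ the nearest marked edge on that path, if there is one. Recompute the components. Now no component containing a marked edge touches a high edge.
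2. For each component containing a marked edge, delete the at most two low edges touching it. Then switch $S$ to $T_i$ on that component.

The result is a matching. The switches lose at most $f_{U_i}-w(T_i)$ in total, because switching $T_i$ on the same components gives a realized matching in $U_i$.

Charge each deletion in (1) to its high edge $h$. Over all steps, $h$ receives at most $\sum_{i:\,\rho^{i+2}\le w_h}2\rho^{i+1}\le4\varepsilon w_h$. Charge the deletions in (2) to a marked edge $e$ of the component. It receives at most $2\varepsilon w_e$, and only in the step with $e\in B_i$. All deletions therefore cost at most $6\varepsilon\cdot13f_E$. ∎

**Proof of Theorem 3.** Apply Proposition 11 to each nonempty window $U_i$, rescaled so that $W=\varepsilon^{-3}$. This gives sets $H_i$ of degree at most $D=2R=O(\varepsilon^{-3}/p+\varepsilon^{-6})$. By Lemma 14,
$$\mathbb E\,\mathrm{opt}\Big(\bigcup_iH_i\Big)\ge(1-78\varepsilon-12\cdot13\varepsilon)\,\mathrm{opt}(G).$$
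Every interval $[x,\rho x]$ meets at most four windows. Lemma 13 with $t=1$ reduces the degree to $5D$ and loses at most $16\cdot12\,\varepsilon\,\mathrm{opt}(G)$. Each edge lies in three windows, so the running time is polynomial. Rescale $\varepsilon$. ∎

## 6. Lower bounds

**Proof of Theorem 4(a).** Put $\alpha=4k\varepsilon\le1/2$. Take $k$ parts of $n$ vertices each. Every transversal is an edge with probability $p$. Every vertex also forms a singleton edge with probability $1-\alpha$. Let $s$ be the expected number of realized singletons.

Any realized matching can be changed to contain all realized singletons without becoming smaller. About $\alpha n$ vertices in each part have no realized singleton. As $n\to\infty$, greedy matching covers all but $o(n)$ of them with high probability. So
$$\mathrm{opt}(G)=s+(1-o(1))\alpha n\le kn.$$

If $H$ has degree $D$, it contains at most $nD$ transversals. Each is realized and avoids all realized singletons with probability $p\alpha^k$. So $\mathrm{opt}(H)\le s+nDp\alpha^k$. An $\varepsilon$-sparsifier may lose at most $\varepsilon kn=\alpha n/4$. For large $n$, this forces $D\ge\alpha^{-(k-1)}/(2p)$. ∎

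**Proof of Theorem 4(b).** A few heavy random edges will select one of exponentially many disjoint induced matchings. The induced matchings are a simple variant of the construction of Fischer et al. [18].

*Payoff edges.* Let $n$ be large, $Q=2n+1$ and $m=Q^n$. Create *ports* $l_x$ and $r_x$ for each $x\in\mathbb Z_Q^n$. For every $x$ and every $u\in\{\pm1\}^n$, add the *payoff edge* $\{l_x,r_{x+u}\}$, with weight $1$ and probability $1$.

Given $s\in\{\pm1\}^n$, call $l_x$ *open* if $\langle x,s\rangle\equiv0\pmod Q$. Call $r_y$ open if $\langle y,s\rangle\equiv n\pmod Q$. If both ends of a payoff edge are open, then $\langle u,s\rangle\equiv n$, which forces $u=s$. So the payoff edges with both ends open form a matching $M_s$ of size $m/Q$, and the matchings $M_s$ are pairwise edge-disjoint.

*A circuit.* Whether a given port is open is a symmetric Boolean function of at most $Qn$ literals in $s$, counted with repetition. Symmetric functions have polynomial-size formulas (see [19]). So each port has a formula of size $n^{O(1)}$, with binary AND and OR gates and literals at the leaves. By adding tautologies, we may assume that each formula has a gate and that each literal occurs somewhere.

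Create $n$ *source* gates. The $i$-th has two output wires, $z_i^+$ and $z_i^-$, carrying the literals $[s_i=1]$ and $[s_i=-1]$. Distribute each literal to its leaves through a balanced binary tree of *copy* gates. Identify the output wire of each formula with its port. Every wire is then produced by one gate, and is either a port or an input of one gate.

For a wire or gate, let $c(\cdot)$ be the number of directed paths from it to ports, with $c=1$ at a port. Then $c(g)$ is the sum of $c$ over the outputs of $g$, and $c(z)=c(g)$ whenever $z$ is an input of $g$. Formula gates have $c(g)=1$. The copy trees have $mn^{O(1)}$ leaves in total and depth $O(n\log n)$. Hence $\sum_gc(g)\le mn^{O(1)}$.

*Gate edges.* Make every wire and every gate a vertex, and add the following edges.

* A non-source gate $g$ has an *off* edge, consisting of $g$ and its outputs. It also has an *on* edge $\{g\}\cup I$ for each minimal set $I$ of inputs that makes it true. These edges have weight $c(g)$ and probability $1$.
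* The $i$-th source $g$ has the edge $\{g,z_i^+\}$, with weight $c(g)$ and probability $1$. It also has the edge $\{g,z_i^-\}$, with weight $2c(g)$ and probability $1/2$. Set $s_i=1$ exactly when the latter edge is realized.

All edges have size at most three, and $s$ is uniformly distributed.

Define the *honest* edge of each gate. For a source, it is the heaviest realized edge. For a false gate, it is the off edge. For a true gate, it is an on edge whose inputs are all true. The honest edges form a matching, of some weight $\Gamma(s)$. Each gate's honest edge covers exactly the false wires among its outputs.

*Honest edges are optimal.* Take any realized matching and process the gates in topological order. Suppose all earlier gates use their honest edges and $g$ does not. We insert the honest edge of $g$ without lowering the weight.

* If $g$ is a true non-source gate, replace its current edge, if any, by the honest edge. No other matching edge covers its true inputs.
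* If $g$ is a false non-source gate, each on edge contains a false input, which is already covered. So $g$ is unmatched. Insert the off edge and delete the edges covering its outputs. These weigh at most $c(g)$ in total.
* If $g$ is a source, replacing its current edge, if any, by the honest edge gains at least $c(g)$. It displaces other edges of weight at most $c(g)$.

None of these changes disturbs an earlier gate. At the end, only payoff edges in $M_s$ can remain. Thus $f_H\le\Gamma(s)+|H\cap M_s|$ for every $H$, with equality for $H=E$. In particular,
$$\mathrm{opt}(G)=\mathbb E\,\Gamma+m/Q\le mn^{O(1)}.$$

If $H$ has degree $D$, it contains at most $mD$ payoff edges, so $\mathbb E|H\cap M_s|\le mD/2^n$. For $D\le2^n/(2Q)$, it follows that
$$\mathrm{opt}(G)-\mathrm{opt}(H)\ge\frac m{2Q}>n^{-C'}\,\mathrm{opt}(G)$$
for an absolute constant $C'$. Taking $n=\lfloor\varepsilon^{-1/C'}\rfloor$ proves the theorem for any $c<1/C'$. ∎
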